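# Congruence meet-semidistributivity is a strong Maltsev condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one explicit finite set of identities that characterizes congruence meet-semidistributive varieties, with no finiteness assumption. This answers a question of Olšák affirmatively, and contradicts the negative answer claimed in a 2025 preprint of Moorhead. The same method shows that having a weak difference term is a strong Maltsev condition.

## 1. Introduction

A variety is *congruence meet-semidistributive*, or SD(∧), if its congruence lattices satisfy
$$\alpha\wedge\beta=\alpha\wedge\gamma\ \Longrightarrow\ \alpha\wedge\beta=\alpha\wedge(\beta\vee\gamma).$$
A *weak difference term* is a term $d$ such that $d(a,b,b)\equiv a\equiv d(b,b,a)$ modulo the commutator $[\theta,\theta]$, whenever $\theta$ is a congruence of a member of the variety and $(a,b)\in\theta$. A *strong Maltsev condition* asks for terms satisfying a fixed finite set of identities.

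### Previous results

Kearnes and Szendrei [KS] and Lipparini [Li] proved that SD(∧) is a Maltsev condition, that is, a countable disjunction of strong ones. For locally finite varieties a single strong condition suffices, by Kozik, Krokhin, Valeriote and Willard [KKVW]. They also showed that four of the six type-omitting classes of Hobby and McKenzie [HM] have no strong characterization. Olšák [O1] found one for the fifth class, the Taylor varieties, without assuming local finiteness.

The sixth class is SD(∧). Olšák [O2] proved that a variety is SD(∧) if and only if it has *$(3+m)$-terms* for some $m$ depending on the variety. These are idempotent terms $f,g_1,g_2$ of arities $3+m$, $3$, $m$ such that the list of the binary terms $f(x,\dots,x,y,x,\dots,x)$ is the corresponding list for $g_1$ followed by that for $g_2$. He asked:

> **Question** [O2, Question 1.1]. Is there a strong Maltsev condition that is equivalent to congruence meet-semidistributivity?

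Moorhead's preprint [Mo] claims that the answer is no. **Theorem A below is incompatible with that claim.** I have not checked the argument of [Mo], and I do not identify the step at which it fails. The proof of Theorem A given here is elementary. It uses only fact (F1) below, the existence of de Bruijn sequences, and the orderability of free groups.

Having a weak difference term is also a Maltsev condition [KS]. For locally finite varieties it is equivalent to being Taylor [HM], and so is strong by Siggers [Si]. I know of no earlier strong characterization for arbitrary varieties.

### New results

If the variables of a term $t$ are indexed by a finite set $\Omega$, we write $t(a_\omega:\omega\in\Omega)$ for the result of substituting $a_\omega$ for the variable with index $\omega$. Let $|u|$ be the number of ones in a binary vector $u$, and put
$$\Pi=\{(u,v)\in\{0,1\}^{16}\times\{0,1\}^{16}:|u|<|v|\},\qquad \delta(u,v)=|v|-|u|\in\{1,\dots,16\}.$$
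For a symbol $q$ with variables indexed by $\Pi$, consider sixteen identities in $x_0,x_1$:
$$q\big(x_{u_i}:(u,v)\in\Pi\big)\approx q\big(x_{v_i}:(u,v)\in\Pi\big)\qquad(1\le i\le16).\tag{Q}$$
Define terms $e_n$ in the variables $x_0,\dots,x_{15}$ by
$$e_n=x_n\quad(0\le n\le 15),\qquad e_n=q\big(e_{n-\delta(\pi)}:\pi\in\Pi\big)\quad(n\ge16).$$
Let
$$J=\{(i,j,k,l)\in\{0,\dots,31\}^4: k+l-i-j\in\{0,1\}\}.$$
For a symbol $r$ with variables indexed by $J$ and a binary term $a(x_0,x_1)$, let $\mathrm N(r,a)$ denote the three identities
$$r(e_i)\approx r(e_k),\qquad r(e_j)\approx r(e_l),\qquad r(x_{k+l-i-j})\approx a(x_0,x_1).$$
Here $r(e_i)$ abbreviates $r(e_i:(i,j,k,l)\in J)$, and similarly for the other expressions.

**Theorem A.** *A variety is congruence meet-semidistributive if and only if it has idempotent terms $q,r$ satisfying* (Q) *and* $\mathrm N(r,x_1)$.

**Theorem B.** *A variety has a weak difference term if and only if it has idempotent terms $q,d,r,r'$ satisfying* (Q), $\mathrm N(r,d(x_0,x_1,x_1))$ *and* $\mathrm N(r',d(x_1,x_1,x_0))$.

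**Corollary C.** *There are absolute constants $m_0,n_0$ such that each of the following is equivalent to SD(∧) for every variety.*

1. *There are $(3+m_0)$-terms.*
2. *There is an idempotent term $f$, with variables indexed by the quadruples $(i,j,k,l)\in\{0,\dots,n_0\}^4$ with $i+j+1=k+l$, such that $f(x_i)\approx f(x_k)$ and $f(x_j)\approx f(x_l)$.*

We do not optimize the constants. In particular, we do not decide whether $m_0=3$ works.

### The method and its sources

Our method has a parallel in Opršal [Op]. He studies Maltsev conditions through the free structure generated by a finite relational structure. His main device standardizes witnesses that depend on the variety. They are enlarged by iterated powers, each embedded diagonally in the next (Tarski's construction), until they all have the same shape. He applies this to witnesses for the *failure* of a condition and obtains primeness theorems.

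We work with witnesses for the *validity* of a condition. Such a witness is a term with variable set $\Omega$, together with some functions $\Omega\to D$. We move it up the tower $D^{\Omega}\subseteq D^{\Omega^2}\subseteq\cdots$, whose diagonal embeddings add dummy coordinates. High enough in the tower we find a witness of the fixed shape (Q), which is a loop in the free structure generated by $(\{0,1\};\Pi)$.

Several ideas are borrowed. The use of words indexing the variables of an iterated term, and the use of Taylor identities when symmetry breaking fails, are modelled on Olšák's loop lemmas [O1, O3]. The count on a tree is a pointwise form of Häggström's mass transport argument [Hä]. Lemma 3 is a standard second moment estimate. The ring in Section 4 is related to the semiring in [O2].

### Quoted facts

* **(F1)** [KK, Theorem 8.1] A variety is SD(∧) if and only if it satisfies an idempotent Maltsev condition that fails in every nontrivial variety of modules.
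* **(F2)** [KS, Corollary 4.5] In a variety satisfying a nontrivial idempotent Maltsev condition, every abelian algebra is quasi-affine. That is, it embeds in an algebra whose operations are polynomial operations of a module.
* **(F3)** [KS, Theorem 4.8] The varieties with a weak difference term are defined by an idempotent Maltsev condition.

Facts (F2) and (F3) are needed only for Theorem B.

## 2. Laws of functions

Fix a variety $\mathcal V$, and identify terms that are equal in $\mathcal V$. For a finite nonempty set $\Omega$, let $I(\Omega)$ be the set of idempotent terms in the variables $x_\omega$, $\omega\in\Omega$.

For $t\in I(\Omega)$ and a map $\varphi$ from $\Omega$ to a finite set $D$, the *law* of $\varphi$ under $t$ is
$$t^\varphi=t(x_{\varphi(\omega)}:\omega\in\Omega)\in I(D).$$
When $t$ is understood, $\varphi\sim\psi$ means $t^\varphi=t^\psi$. This is simply an identity of $\mathcal V$; the probabilistic language is only a mnemonic. Since $t^{\chi\circ\varphi}=(t^\varphi)^\chi$, applying the same map $\chi$ to two functions with equal laws gives functions with equal laws.

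An *event* of $t$ is a subset of $\Omega$, identified with its indicator function. Its law belongs to $I(\{0,1\})$.

For $s\in I(\Omega)$ and $t\in I(\Omega')$, the usual star product is
$$s*t=s\Big(t\big(x_{(\omega,\omega')}:\omega'\in\Omega'\big):\omega\in\Omega\Big)\in I(\Omega\times\Omega').$$
It is associative, and we write $t^{*n}$ for its powers. We never permute its factors.

**Lemma 1.** *Let $t_j\in I(\Omega_j)$ and $t=t_1*\cdots*t_n$.*

**(a) Deletion.** *If $j_1<\dots<j_k$, then $(\omega_{j_1},\dots,\omega_{j_k})$ has law $t_{j_1}*\cdots*t_{j_k}$ under $t$.*

**(b) Adaptive choice.** *Let $\varphi_j:\Omega_1\times\dots\times\Omega_j\to D_j$ and $b_j\in I(D_j)$. Suppose that, for every $j$ and all $\omega_1,\dots,\omega_{j-1}$, the map $\varphi_j(\omega_1,\dots,\omega_{j-1},\cdot)$ has law $b_j$ under $t_j$. Then $(\varphi_1,\dots,\varphi_n)$ has law $b_1*\cdots*b_n$ under $t$.*

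*Proof.* (a) If the substituted variable does not depend on $\omega_j$, then each occurrence of $t_j$ at level $j$ has identical arguments. Idempotence removes that level. Repeat for each omitted coordinate.

(b) For fixed $\omega_1,\dots,\omega_{n-1}$, the innermost subterm after substitution equals
$$b_n\big(x_{(\varphi_1,\dots,\varphi_{n-1},c)}:c\in D_n\big).$$
This depends on $\omega_1,\dots,\omega_{n-1}$ only through $(\varphi_1,\dots,\varphi_{n-1})$. By induction, that tuple has law $b_1*\cdots*b_{n-1}$ under $t_1*\cdots*t_{n-1}$. Substituting the displayed terms into this identity gives the claim. ∎

## 3. Sixteen pairs suffice

A *paradox* in $\mathcal V$ consists of a term $t\in I(\Omega)$ and pairs of events $A_i\sim B_i$, $1\le i\le m$, such that
$$\sum_i A_i(\omega)<\sum_i B_i(\omega)\qquad\text{for every }\omega\in\Omega.$$
For example, the semilattice term $x_1\vee x_2$ has the paradox $\{1\}\sim\{1,2\}$, $\{2\}\sim\{1,2\}$, after each variable is duplicated and one further dummy copy is placed outside all the events. More simply, a majority term has the paradox $\varnothing\sim\{i\}$, $i=1,2,3$. Real convex combinations have no paradox, as one sees by taking expectations.

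**Theorem 2.** *If $\mathcal V$ has a paradox, then it has a paradox with $16$ pairs. Consequently it has an idempotent term satisfying* (Q).

The second statement follows from the first. A paradox with 16 pairs defines a map $((A_i)_i,(B_i)_i):\Omega\to\Pi$, and the law of this map satisfies (Q).

To prove the first statement, fix a paradox. For each of its pairs $(A_i,B_i)$, append the pair $(\Omega\setminus A_i,\Omega\setminus A_i)$. With $m$ now denoting the new number of pairs, we have pointwise
$$\frac1m\sum_{i=1}^m A_i=\frac12,\qquad \frac1m\sum_{i=1}^m B_i\ge\frac12+\frac1m.\tag{1}$$
Put $K=32m^4$.

### 3.1. Many tests with few failures

**Lemma 3.** *For every $N\ge1$ there are $n$ and events $S_\nu,T_\nu$ of $t^{*n}$, for $0\le\nu<N$, such that:*

1. *all $2N$ events have the same law;*
2. *for each $w\in\Omega^n$, at most $K$ indices $\nu$ satisfy $(S_\nu(w),T_\nu(w))\ne(0,1)$.*

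The point is that $K$ does not depend on $N$.

*Proof.* Let $(c_j)_{j\in\mathbb Z}$ be a de Bruijn sequence of order $N$ over $\{1,\dots,m\}$. It has period $m^N$, and each word of length $N$ starts exactly once per period. Put
$$L=8mN\,m^N,\qquad n=L+N,\qquad \vartheta=\tfrac12+\tfrac1{2m}.$$
For $w\in\Omega^n$ define
$$a_\nu(w)=\frac1L\sum_{j=1}^L A_{c_j}(w_{j+\nu}),\qquad b_\nu(w)=\frac1L\sum_{j=1}^L B_{c_j}(w_{j+\nu}).$$
Let $S_\nu$ be the event $a_\nu>\vartheta$, and let $T_\nu$ be the event $b_\nu>\vartheta$.

By Lemma 1, the vector $(A_{c_j}(w_{j+\nu}))_{j=1}^L$ has law $t^{A_{c_1}}*\cdots*t^{A_{c_L}}$ for every $\nu$. The corresponding vector with $B$ in place of $A$ has the same law, because $t^{A_i}=t^{B_i}$. All our events are obtained from these vectors by the same threshold function. This proves the first assertion.

For the second, fix $w$, put $k=16m^4$, and let $W$ be any set of $k$ indices. Define
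$$p_j(i)=\frac1k\,\big|\{\nu\in W:c_{j-\nu}=i\}\big|.$$
For uniformly random $j\in\{1,\dots,L\}$, the letters $c_{j-\nu}$, $\nu\in W$, are independent and uniform in the ordinary sense. So $p_j(i)$ has mean $1/m$ and variance at most $1/(4k)$. By Cauchy–Schwarz,
$$\frac1L\sum_{j=1}^L\sum_{i=1}^m\Big|p_j(i)-\frac1m\Big|\le\frac m{2\sqrt k}=\frac1{8m}.\tag{2}$$

We have $a_\nu(w)=\frac1L\sum_{j=\nu+1}^{\nu+L}A_{c_{j-\nu}}(w_j)$. Changing the range of summation to $1,\dots,L$ changes this by at most $N/L\le 1/(8m)$. Hence the average of $a_\nu(w)$ over $\nu\in W$ is within $1/(8m)$ of
$$\frac1L\sum_{j=1}^L\sum_{i=1}^m p_j(i)A_i(w_j).$$
The same holds for $b_\nu$ and $B_i$. By (1) and (2),
$$\frac1k\sum_{\nu\in W}a_\nu(w)\le\frac12+\frac1{4m}<\vartheta<\frac12+\frac3{4m}\le\frac1k\sum_{\nu\in W}b_\nu(w).$$
Since $W$ was arbitrary, fewer than $k$ indices have $S_\nu(w)=1$, and fewer than $k$ have $T_\nu(w)=0$. Finally, $2k=K$. ∎

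### 3.2. The new term

Let $\Gamma$ be the free group on $g_1,\dots,g_7$, with identity element $o$. Fix a linear order on $\Gamma$ that is invariant under left multiplication. Give $\Gamma$ the metric of its Cayley tree, whose edges are $\{\gamma,\gamma g_i\}$. Left multiplication also preserves this tree.

Let $\Delta$ and $\Delta^+$ be the balls about $o$ of radii $2K$ and $2K+1$. Put
$$P=\binom{|\Delta|}{2},\qquad h=3(2P+1),\qquad N=|\Omega|^h.$$
Apply Lemma 3 with this $N$, and identify its index set with $\Omega^h$.

Our sample points are the pairs $(y,w)$, where $w\in\Omega^n$ and
$$y=(y_{\tau,\gamma}:1\le\tau\le h,\ \gamma\in\Delta^+)$$
is an array with entries in $\Omega$. Order the coordinates of $y$ first by the *layer* $\tau$, and within each layer by the order of $\Gamma$. Put the coordinates of $w$ last. From now on, laws of functions of $(y,w)$ are taken under
$$\big(t^{*|\Delta^+|}\big)^{*h}*t^{*n},$$
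with the coordinates in this order.

The *label* of a vertex $\gamma$ is $\lambda(\gamma)=(y_{1,\gamma},\dots,y_{h,\gamma})\in\Omega^h$. Call $\gamma$ *bad* if
$$\big(S_{\lambda(\gamma)}(w),T_{\lambda(\gamma)}(w)\big)\neq(0,1).$$
At each sample point, the bad vertices carry at most $K$ distinct labels. Say that there is a *collision* if two distinct vertices of $\Delta$ have the same label.

We construct three families of pairs of events.

### 3.3. A pair for the case that $o$ is not bad

Put
$$S(y,w)=S_{\lambda(o)}(w),\qquad T(y,w)=T_{\lambda(o)}(w).$$
For every fixed $y$, both functions of $w$ have the common law of Lemma 3. Apply Lemma 1(b) to the two blocks $y$ and $w$, with $\varphi_1$ mapping to a one-point set. We obtain
$$S\sim T,\qquad\text{and}\qquad (S,T)=(0,1)\ \text{ if $o$ is not bad}.\tag{3}$$

### 3.4. Seven pairs for the case that $o$ is bad and there is no collision

For the moment, extend $y$ arbitrarily to all vertices of $\Gamma$. Join two bad vertices if their distance is at most 2, and call the resulting components *clusters*. A cluster is *small* if it has at most $K$ vertices. The *root* of a small cluster is its least element.

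Let $U_i(\gamma)$ be the event that $\gamma$ belongs to a small cluster and that $\gamma g_i$ is farther than $\gamma$ from the root of that cluster, in the tree metric.

A small cluster containing $\gamma$ lies in $\gamma\Delta$. If the cluster of $\gamma$ is not small, then by adding one vertex at a time we find a connected subset of it that has $K+1$ vertices, contains $\gamma$, and lies in $\gamma\Delta$. Thus $U_i(\gamma)$ depends only on $w$ and the labels in $\gamma\Delta$. In particular, $U_i(o)$ and $U_i(g_i^{-1})$ do not depend on the extension of $y$.

Left multiplication preserves both distance and order. Hence there is a function $u_i$, independent of $\gamma$, such that
$$U_i(\gamma)=u_i\big((y_{\tau,\gamma\eta})_{1\le\tau\le h,\ \eta\in\Delta},\,w\big).$$
The map $(\tau,\eta)\mapsto(\tau,\gamma\eta)$ is increasing. So by Lemma 1(a), the argument of $u_i$ has law $t^{*(h|\Delta|+n)}$ both for $\gamma=o$ and for $\gamma=g_i^{-1}$. Therefore
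$$U_i(g_i^{-1})\sim U_i(o)\qquad(1\le i\le7).\tag{4}$$

Suppose $U_i(g_i^{-1})=U_j(g_j^{-1})=1$ with $i\neq j$. Then $g_i^{-1}$ and $g_j^{-1}$ are bad and at distance 2, so they lie in the same small cluster. Both are neighbours of $o$ that are closer to its root than $o$ is. This is impossible in a tree. Thus
$$\sum_{i=1}^7U_i(g_i^{-1})\le1\quad\text{everywhere}.\tag{5}$$

Now suppose that $o$ is bad and there is no collision. Then $\Delta$ contains at most $K$ bad vertices, so the cluster of $o$ is small. All but at most one of the neighbours of $o$ are farther from the root than $o$ is. Thus
$$\sum_{i=1}^7U_i(o)\ge6\quad\text{if $o$ is bad and there is no collision}.\tag{6}$$

### 3.5. Six pairs for the case of a collision

By (1), for each $\omega\in\Omega$ we can choose $i(\omega)$ with $\omega\in B_{i(\omega)}\setminus A_{i(\omega)}$. Define $f_0,f_1:\Omega^2\to\{0,1\}$ by
$$f_0(\omega,\omega')=A_{i(\omega)}(\omega'),\qquad f_1(\omega,\omega')=B_{i(\omega)}(\omega').$$
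Then $f_\varepsilon(\omega,\omega)=\varepsilon$ for $\varepsilon=0,1$. Under $t*t$, both functions have the law
$$b=t\big(t^{A_{i(\omega)}}:\omega\in\Omega\big)=t\big(t^{B_{i(\omega)}}:\omega\in\Omega\big).$$

Fix a list of the $P$ pairs $\gamma<\gamma'$ in $\Delta$. Call a pair *alive at layer $\tau$* if $y_{\tau',\gamma}=y_{\tau',\gamma'}$ for all $\tau'<\tau$. At layer $\tau$, select the first alive pair, or the first pair of the list if none is alive. For the selected pair put
$$z_\tau=(y_{\tau,\gamma},y_{\tau,\gamma'}).$$

The selection depends only on earlier layers. Once these are fixed, $z_\tau$ consists of two fixed coordinates of layer $\tau$, in increasing order. By Lemma 1(a) it has law $t*t$ under the term $t^{*|\Delta^+|}$ of that layer, so $f_0(z_\tau)$ and $f_1(z_\tau)$ have law $b$. By Lemma 1(b) and deletion of $w$,
$$\big(f_{\varepsilon_1}(z_1),\dots,f_{\varepsilon_h}(z_h)\big)\ \text{ has law } b^{*h}\ \text{ for every fixed }\varepsilon\in\{0,1\}^h.\tag{7}$$

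Divide the layers into three blocks of $2P+1$ layers each. For $\sigma\in\{0,1\}^3$, let $\xi^\sigma\in\{0,1\}^3$ have as its $j$th entry the majority value of $f_{\sigma_j}(z_\tau)$ over the layers $\tau$ in block $j$. By (7), the law of $\xi^\sigma$ does not depend on $\sigma$.

Fix a six-element set $\Sigma\subseteq\{0,1\}^3$. For $\sigma\in\Sigma$, let $C_\sigma$ be the event $\xi^{(0,0,0)}=\sigma$, and let $C'_\sigma$ be the event $\xi^\sigma=\sigma$. The events $C_\sigma$ are disjoint, so
$$C_\sigma\sim C'_\sigma,\qquad\text{and}\qquad\sum_{\sigma\in\Sigma}C_\sigma\le1\ \text{ everywhere}.\tag{8}$$

Suppose there is a collision. Then some pair is alive at every layer, so the selected pair is always alive. Whenever the two entries of $z_\tau$ differ, the selected pair is not alive at any later layer. This can happen at most $P$ times. So in a majority of the layers of each block, $z_\tau$ has equal entries and $f_\varepsilon(z_\tau)=\varepsilon$. It follows that $\xi^\sigma=\sigma$ for all $\sigma$. Thus
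$$\sum_{\sigma\in\Sigma}C'_\sigma=6\quad\text{if there is a collision}.\tag{9}$$

### 3.6. The count

Take three copies of $(S,T)$, the seven pairs in (4), and the six pairs in (8). We claim that at every sample point
$$3S+\sum_{i=1}^7U_i(g_i^{-1})+\sum_{\sigma\in\Sigma}C_\sigma\ <\ 3T+\sum_{i=1}^7U_i(o)+\sum_{\sigma\in\Sigma}C'_\sigma .$$

* If $o$ is not bad, then by (3), (5) and (8) the left side is at most 2 and the right side is at least 3.
* If $o$ is bad, then by (5) and (8) the left side is at most 5. By (6) or (9) the right side is at least 6.

These 16 pairs form a paradox, which proves Theorem 2. ∎

## 4. Linear certificates

Let $R$ be the abelian group generated by symbols $[a]$, $a\in I(\{0,1\})$, subject to the relations
$$[t^{A\cup A'}]=[t^A]+[t^{A'}]\tag{10}$$
for all idempotent terms $t$ and all disjoint events $A,A'$ of $t$. Taking both events empty gives $[x_0]=0$.

**Lemma 4.** *The rule $[a][b]=[a(x_0,b)]$ makes $R$ a ring, possibly zero, with identity $[x_1]$. The assignment*
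$$t\longmapsto\hat t=\sum_{\omega}[t^{\{\omega\}}]\,x_\omega$$
*is a clone homomorphism from the idempotent terms of $\mathcal V$ to the terms of left $R$-modules.*

*Proof.* If $a=s^A$ and $b=t^B$, then $a(x_0,b)=(s*t)^{A\times B}$. So the product respects (10) in each argument and extends bilinearly to $R$. Associativity and the identity law follow by substitution.

The assignment sends variables to variables. By (10), each $\hat t$ is idempotent and $\widehat{t^\varphi}=(\hat t)^\varphi$. By the definition of the product, $\widehat{s*t}=\hat s*\hat t$.

For idempotent terms in any variety, the composition $s(t_1,\dots,t_n)$ is the law of the map $(i,\omega_1,\dots,\omega_n)\mapsto\omega_i$ under $s*t_1*\cdots*t_n$. Hence composition is preserved too. ∎

**Lemma 5.** *Let $Z_1,\dots,Z_n$ be events of an idempotent term $s$ with $\sum_j[s^{Z_j}]=0$ in $R$. Then there are an idempotent term $t=s*s'$ and events $A_i\sim B_i$ of $t$ such that, pointwise,*
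$$\sum_jZ_j=\sum_i(B_i-A_i).$$
*Here the $Z_j$ are regarded as functions of the first coordinate. In particular, if the $Z_j$ cover the variable set of $s$, then $\mathcal V$ has a paradox.*

*Proof.* In the free abelian group on $I(\{0,1\})$ we have
$$\sum_js^{Z_j}=\sum_{k=1}^p\varepsilon_k\Big(s_k^{E_k\cup E'_k}-s_k^{E_k}-s_k^{E'_k}\Big),$$
where $\varepsilon_k=\pm1$ and $E_k,E'_k$ are disjoint events of an idempotent term $s_k$. Regard all these events as events of $t=s*s_1*\cdots*s_p$. By Lemma 1(a), their laws do not change.

The formal signed sum of events
$$\sum_jZ_j-\sum_k\varepsilon_k\big((E_k\cup E'_k)-E_k-E'_k\big)$$
has pointwise value $\sum_j Z_j$. Each law occurs in it equally often with a plus sign and with a minus sign. Pair the positive events $B_i$ with the negative events $A_i$ so that paired events have equal laws. ∎

We can reduce the number of pairs to two if we allow large integer values.

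**Lemma 6.** *Let $a\in I(\{0,1\})$ satisfy $[a]=0$. Then some idempotent term has nonnegative integer-valued functions $X\sim X'$ and $Y\sim Y'$ such that $X'+Y'-X-Y$ is an event with law $a$. If $a=x_1$, this event can be taken to be the constant function $1$.*

*Proof.* Start with an event of law $a$. If $a=x_1$, take the full event of a one-variable term. Otherwise take the event $\{1\}$ of $a$ itself.

Lemma 5 gives a term $t$, an event $Z$ of law $a$, and events $A_i\sim B_i$ with $Z=\sum_{i=1}^m(B_i-A_i)$. We may assume $m\geq1$. Put
$$H_i=m+\sum_{j\le i}(B_j-A_j)\ge0,$$
so that $H_0=m$ and $H_m=m+Z$. Under $t^{*m}$, define
$$X=\sum_{i=1}^mA_i(\omega_i),\quad X'=\sum_{i=1}^mB_i(\omega_i),\quad Y=\sum_{i=1}^{m-1}H_i(\omega_i),\quad Y'=\sum_{i=1}^{m-1}H_i(\omega_{i+1}).$$
Lemma 1(b) gives $X\sim X'$, and Lemma 1(a) gives $Y\sim Y'$. Finally,
$$X'-X=\sum_{i=1}^m\big(H_i(\omega_i)-H_{i-1}(\omega_i)\big)=Y-Y'+Z(\omega_m),$$
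and $Z(\omega_m)$ has law $a$. ∎

## 5. Bounding the integers

The values in Lemma 6 depend on $\mathcal V$. We remove this dependence by representing each integer $n$ by the term $e_n$, which has only sixteen variables.

**Lemma 7.** *Let $q\in I(\Pi)$, and let $a\in I(\{0,1\})$ satisfy $[a]=0$. Then some $r\in I(J)$ satisfies $\mathrm N(r,a)$.*

*Proof.* Let $F=I(\{0,\dots,15\})$, regarded as an algebra whose operations are the idempotent terms of $\mathcal V$. For nonnegative integers $i,j,k,l$ with $k+l-i-j\in\{0,1\}$, put
$$\langle i,j,k,l\rangle=(e_i,e_j,e_k,e_l,x_{k+l-i-j})\in F^5.$$
Let $M\le F^5$ be generated by the tuples with $(i,j,k,l)\in J$.

We show by induction on $i+j+k+l$ that every $\langle i,j,k,l\rangle$ lies in $M$. If $i,j\le15$, or if $k,l\le15$, then all four numbers are at most 31 and the tuple is a generator. Otherwise one of $i,j$ and one of $k,l$ is at least 16. Suppose $i,k\ge16$; the other cases are symmetric. Then
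$$\langle i,j,k,l\rangle=q\big(\langle i-\delta(\pi),\,j,\,k-\delta(\pi),\,l\rangle:\pi\in\Pi\big).$$
In coordinates 1 and 3 this is the definition of $e_i$ and $e_k$. In the other coordinates it is idempotence. The arguments on the right lie in $M$ by induction, which proves the claim.

Let $t\in I(\Omega)$ and $X,Y,X',Y'$ be given by Lemma 6. Then
$$t\big(\langle X(\omega),Y(\omega),X'(\omega),Y'(\omega)\rangle:\omega\in\Omega\big)\in M.$$
Substituting $e_n$ for $x_n$ in the identity $t^X=t^{X'}$ shows that coordinates 1 and 3 of this tuple are equal. Likewise, coordinates 2 and 4 are equal. Coordinate 5 is $a$.

Write this tuple as a term $r\in I(J)$ applied to the generators of $M$. The three equalities are then exactly $\mathrm N(r,a)$. ∎

For the converse, call an operation on an abelian group $H$ *additive* if it is a group homomorphism $H^n\to H$.

**Lemma 8.** *Suppose that idempotent additive operations $q,r,a$ on $H$ satisfy* (Q) *and $\mathrm N(r,a)$. Then $a$ is the first projection.*

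*Proof.* Fix $z\in H$ and substitute $x_n=nz$ for $0\le n\le15$. Summing the sixteen identities (Q) gives $q(\delta(\pi)z:\pi\in\Pi)=0$. By induction, for $n\ge16$,
$$e_n=q\big(nz-\delta(\pi)z:\pi\in\Pi\big)=nz.$$
Now $\mathrm N(r,a)$ gives
$$a(0,z)=r\big((k+l-i-j)z\big)=r(kz)+r(lz)-r(iz)-r(jz)=0.$$
Since $z$ was arbitrary, $a(z',z)=a(z',z')+a(0,z-z')=z'$ for all $z,z'$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $\mathcal V$ be SD(∧). By Lemma 4, the variety of $R$-modules satisfies every idempotent Maltsev condition that $\mathcal V$ satisfies. By (F1), $R$ is the zero ring, so $[x_1]=0$. (This also follows directly from Olšák's $(3+m)$-terms, since they and (10) give $[x_1]=2[x_1]$.)

Lemma 5, applied to the full event of a one-variable term, gives a paradox. Theorem 2 gives an idempotent $q$ satisfying (Q). Lemma 7 gives an idempotent $r$ satisfying $\mathrm N(r,x_1)$.

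Conversely, suppose that a module has idempotent term operations satisfying these identities. By Lemma 8 its two binary projections coincide, so it is trivial. The identities therefore form an idempotent Maltsev condition that fails in every nontrivial variety of modules. By (F1), they imply SD(∧). ∎

**Proof of Theorem B.** Suppose $\mathcal V$ has a weak difference term. Let $\mathcal V^{\mathrm{id}}$ be the variety whose clone consists of the idempotent terms of $\mathcal V$. By (F3), it has a weak difference term $d(x_1,x_2,x_3)$.

By Lemma 4, the set $R$ with the operations $\hat t$ is an algebra in $\mathcal V^{\mathrm{id}}$. It is abelian, being a reduct of a module, so $\hat d$ is a Maltsev operation on it. Hence
$$[d(x_0,x_1,x_1)]=\hat d(0,1,1)=0,\qquad[d(x_1,x_1,x_0)]=\hat d(1,1,0)=0.$$
These two binary terms are the laws of the events $\{2,3\}$ and $\{1,2\}$ of $d$, which cover $\{1,2,3\}$. Lemma 5 gives a paradox, Theorem 2 gives $q$, and Lemma 7 gives $r$ and $r'$.

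Conversely, suppose $\mathcal V$ has the stated terms. Let $\mathcal W$ be the variety defined by the identities of Theorem B, including idempotence. No projection satisfies (Q), since $u\ne v$ for every $(u,v)\in\Pi$. So (F2) applies to $\mathcal W$.

We first show that $d$ is Maltsev on every abelian algebra $\mathbf B\in\mathcal W$. By (F2), we may regard $B$ as a subset of a module, with operations given by module polynomials. After a translation, $0\in B$. By idempotence these polynomials have zero constant term, so they are additive.

Let $H$ be the subgroup generated by $B$. Since $0\in B$, the set $B^n$ generates the group $H^n$ for each $n$. Therefore $H$ is closed under the operations and satisfies every identity of $\mathbf B$. By Lemma 8, $d$ is Maltsev on $H$, and hence on $B$.

Now let $\theta$ be a congruence of some $\mathbf A\in\mathcal V$. The congruence $\theta/[\theta,\theta]$ of $\mathbf A/[\theta,\theta]$ is abelian. Each of its classes, with the idempotent operations $q,d,r,r'$, is an abelian algebra in $\mathcal W$. So $d$ is Maltsev on each class, which says that $d$ is a weak difference term. ∎

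**Proof of Corollary C.** Let $\mathcal U$ be the variety defined by the identities of Theorem A, including idempotence. By that theorem, $\mathcal U$ is SD(∧) and is interpretable in every SD(∧) variety.

By Olšák's theorem, $\mathcal U$ has $(3+m_0)$-terms for some $m_0$. Hence every SD(∧) variety has them. The converse is part of the same theorem.

For the second condition, apply Lemma 6 to $\mathcal U$ with $a=x_1$. Let $n_0$ bound the values of $X,Y,X',Y'$. The law of $(X,Y,X',Y')$ is the required term $f$, and it transfers to every SD(∧) variety. Conversely, in a module with such a term, substituting $x_n=nz$ gives $z=f((k+l-i-j)z)=0$. So (F1) applies. ∎
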